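\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Tor}{Tor}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}
\title{Depth of square free factors of given Stanley depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $J\subsetneq I$ be square free monomial ideals of a polynomial algebra over a field, with $I$ generated in degrees $\geq d$. We prove that if the Stanley depth of $I/J$ is $d+s$, then its depth is at most $d+110s^3$. The case $s=0$ is a theorem of D.~Popescu. For every $s\geq1$ the depth can reach $d+\lceil 10s/9\rceil$, even when $J=0$. In particular, Stanley's Conjecture is false for monomial ideals. The difference between depth and Stanley depth is unbounded, both for ideals and for Cohen--Macaulay Stanley--Reisner rings.

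\medskip\noindent
{\it Key words}: Monomial ideals, Depth, Stanley depth.\\
{\it 2020 Mathematics Subject Classification}: Primary 13C15, Secondary 13F55, 05E45.
\end{abstract}

\section*{Introduction}

Let $K$ be any field, $S=K[x_1,\ldots,x_n]$, and $J\subsetneq I$ square free monomial ideals of $S$. We allow $J=0$ and $I=S$. Let $d\geq 0$ be an integer such that every monomial of $I\setminus J$ has degree $\geq d$. Popescu \cite[Theorem 4.3]{P1} proved that $\sdepth_SI/J=d$ implies $\depth_SI/J=d$. Theorem \ref{main} extends this to all values of the Stanley depth:
$$\sdepth_SI/J=d+s\quad\Longrightarrow\quad\depth_SI/J\leq d+110s^3.$$
The excess of the depth over $d$ is thus bounded independently of $d$, $n$, $K$ and the number of generators. For $s=1$ we obtain $\depth_SI/J\leq d+11$.

Stanley's Conjecture \cite{S} predicted the bound $d+s$. For $s=1$ this is \cite[Conjecture 2]{P3}, which holds when $I$ has at most four generators of degree $d$ (see \cite{PZ}, \cite{P4}, \cite[Theorem 3]{P3}). Numerical conditions which bound the depth are given in \cite{P2}. Duval, Goeckner, Klivans and Martin \cite{DGKM} disproved Stanley's Conjecture by examples of depth $4$ and Stanley depth $3$, one of them with $d=2$ and $s=1$. To our knowledge, no bound on $\depth_SI/J-d$ in terms of $s$ alone was known for any $s\geq1$.

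The examples of \cite{DGKM} left open the inequalities
$$\sdepth_SI\geq\depth_SI,\qquad \sdepth_SS/J\geq\depth_SS/J-1$$
(see \cite{KY}). Both follow from a conjecture of Katth\"an on Betti posets \cite{K2}. Theorems \ref{ring} and \ref{ideal} show that both are false, by an arbitrarily large amount. Corollary \ref{all} says that $s=0$ is the only value for which the bound $d+s$ always holds, even if $J=0$. We do not determine the optimal bound, which lies between a linear and a cubic function of $s$ (Remark \ref{open}).

Section 1 turns a lower bound on the depth into weights on the square free monomials of $I\setminus J$. In Section 2 we use these weights to choose a Stanley decomposition. Sections 3 and 4 contain the examples. They are built from a relative complex of \cite{DGKM}, by repeating the gluing and pigeonhole argument of that paper.

\section{Shadows in factors of square free monomial ideals}

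We identify a square free monomial with its support in $[n]$. Let $P$ be the poset of square free monomials of $I\setminus J$, and let $P_j$ consist of those of degree $d+j$. The poset $P$ is convex: if $f\subseteq T$ are in $P$, then so is every element of $[f,T]=\{c: f\subseteq c\subseteq T\}$. By \cite{HVZ}, $\sdepth_SI/J$ is the largest $t$ such that $P$ has a partition into intervals $[f,T]$ with all $|T|\geq t$. For $B\subseteq P_j$ let $\Gamma(B)$ be the set of elements of $P_{j+1}$ which contain an element of $B$.

Throughout this section we suppose that $k\geq1$ and $\depth_SI/J\geq d+k$.

Let $N=\bigoplus_jN_j$, where $N_j$ is the vector space with basis $e_f$, $f\in P_j$. It is a module over the exterior algebra on $e_1,\ldots,e_n$: the product $e_ie_f$ is $e_i\wedge e_f=\pm e_{f\cup\{i\}}$ if $i\notin f$ and $f\cup\{i\}\in P$, and it is zero otherwise. The first lemma uses Hochster's computation of local cohomology and the Bernstein--Gelfand--Gelfand complex of $N$ (compare \cite{AAH}).

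\begin{Lemma}\label{socle}
If $K$ is infinite, there are linear forms $\theta_1,\ldots,\theta_k$ in $e_1,\ldots,e_n$ such that no nonzero element of $N_j$, $j<k$, is killed by all of them.
\end{Lemma}

\begin{proof}
Let $R=K[y_1,\ldots,y_n]$ and consider the complex
$$\mathcal C:\quad 0\to N_0\otimes R\to N_1\otimes R\to\cdots\to N_k\otimes R$$
with differential $\sum_ie_i\otimes y_i$. Give $e_f\otimes y^\alpha$ the degree $\mathbf 1_f-\alpha\in\mathbb Z^n$, which the differential preserves. The component of degree $\beta$ vanishes unless all $\beta_i\leq1$. In that case it has one basis element for each $f\in P_0\cup\cdots\cup P_k$ containing $\tau=\{i:\beta_i=1\}$.

The localization of $I/J$ at a square free monomial $f$, taken in degree $-\mathbf 1_\tau$, is $K$ if $\tau\subseteq f\in P$ and zero otherwise. So the above component is the part of degree $-\mathbf 1_\tau$ of the \v Cech complex of $I/J$, up to position $d+k$. Its cohomology at $N_j\otimes R$, $j<k$, is therefore $H^{d+j}_{\mathfrak m}(I/J)_{-\mathbf 1_\tau}=0$.

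Thus $\mathcal C$ is a free resolution of the cokernel $G$ of its last map, and $\pd_RG\leq k$. By the Auslander--Buchsbaum formula there are $n-k$ independent linear forms of $R$ which form a $G$-regular sequence (if $G=0$, take any independent forms). Let $\bar R=K[z_1,\ldots,z_k]$ be the quotient of $R$ by them. Then $\Tor_i^R(G,\bar R)=0$ for $i>0$, so $\mathcal C\otimes\bar R$ is exact at the positions $j<k$. Write its differential as $\sum_a\theta_a\otimes z_a$. If $v\in N_j$ is killed by all $\theta_a$, then $v\otimes1$ is a cycle and hence a boundary. Boundaries have no constant term, so $v=0$.
\end{proof}

The next result is a version of the local LYM inequality for $P$.

\begin{Proposition}\label{shadow}
If $0\leq j<k$ and $B\subseteq P_j$, then $(j+1)|\Gamma(B)|\geq(k-j)|B|$.
\end{Proposition}

\begin{proof}
Extending $K$ changes neither $P$ nor the depth, so we may use the forms of Lemma \ref{socle}. For $U\subseteq[k]$ let $\theta_U$ be the product of the $\theta_a$, $a\in U$, in increasing order. Let $0\leq i\leq k$ and $v\in N_i$. For $T\in P_k$ and $|U|=k-i$, let $v(T,U)$ be the coefficient of $e_T$ in $\theta_Uv$. If $v\neq0$, then some $v(T,U)$ is nonzero, by $k-i$ applications of Lemma \ref{socle} and because $\theta_a^2=0$.

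Order the pairs $(T,U)$ first by a fixed total order on $P_k$ and then by $\sum_{a\in U}2^a$. The leading pair of $v\neq0$ is the largest pair with $v(T,U)\neq0$. The nonzero elements of a subspace $W\subseteq N_i$ have exactly $\dim W$ distinct leading pairs. Moreover, $(\theta_av)(T,U')$ is $\pm v(T,U'\cup\{a\})$ if $a\notin U'$, and it is zero otherwise. So if $(T,U)$ leads $v$ and $a\in U$, then $(T,U\setminus\{a\})$ leads $\theta_av$.

Each $\theta_a$ maps the span of $B$ into the span of $\Gamma(B)$. Hence each of the $|B|$ leading pairs of the first space gives $k-j$ leading pairs of the second. A pair $(T,U')$ arises in this way at most $k-|U'|=j+1$ times.
\end{proof}

\begin{Remark}\label{hall}
For $k=1$ and $j=0$ this is Hall's condition for matching $P_0$ into $P_1$. A matching gives $\sdepth_SI/J\geq d+1$, so we recover \cite[Theorem 4.3]{P1}. For $B=P_0\neq\emptyset$ we get $\depth_SI/J\leq d+|P_1|/|P_0|$, which contains \cite[Theorem 2.2]{P1}.
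\end{Remark}

Let $1\leq m\leq k$. Given positive weights $\eta(T)$, $T\in P_m$, we set
$$\eta(f)=\sum_{T\in P_m,\ T\supseteq f}\eta(T)\qquad\text{for } f\in P_0\cup\cdots\cup P_m.$$
These numbers are positive, since $\Gamma(\{f\})\neq\emptyset$ for $f\in P_j$, $j<k$. The first part of the next lemma is a matrix scaling argument.

\begin{Lemma}\label{weights}
If $\lambda>m/(k-m+1)$, the weights can be chosen so that:
\begin{enumerate}
\item $\displaystyle\sum_{b\in P_{m-1},\ b\subset T}\frac{\eta(T)}{\eta(b)}\leq\lambda$ for all $T\in P_m$;
\item $\displaystyle\sum_{f\in P_{j-i},\ f\subset c}\frac{\eta(c)}{\eta(f)}\leq\frac{(m\lambda)^i}{i!}$ for all $1\leq i\leq j\leq m$ and $c\in P_j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Put $\lambda_0=m/(k-m+1)$. Write $\eta(T)=e^{-u_T}$ with $u_T\geq0$, and consider
$$\Psi(u)=\lambda\sum_{T\in P_m}u_T+\sum_{b\in P_{m-1}}\log\eta(b).$$
For $b\in P_{m-1}$ let $u_b=\min_{T\supset b}u_T$, so that $\log\eta(b)\geq-u_b$. By Proposition \ref{shadow},
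$$|\{b:u_b>t\}|\leq\lambda_0|\{T:u_T>t\}|\qquad\text{for all }t\geq0.$$
Integration over $t$ gives $\sum u_b\leq\lambda_0\sum u_T$. Hence $\Psi(u)\geq(\lambda-\lambda_0)\sum u_T$, and $\Psi$ attains a minimum on $[0,\infty)^{P_m}$. At that point $\partial\Psi/\partial u_T\geq0$ for all $T$, which is (1).

(2) First let $i=1$, and let $Y=\{x\in c: c\setminus\{x\}\in P\}$. If $x\in Y$ and $c\subseteq T\in P_m$, then $T\setminus\{x\}\in P_{m-1}$ by convexity. Multiply (1) by $\eta(T)$, sum over $T\supseteq c$ and use the Cauchy--Schwarz inequality:
$$\lambda\eta(c)\geq\sum_{x\in Y}\sum_{T\supseteq c}\frac{\eta(T)^2}{\eta(T\setminus\{x\})}\geq\sum_{x\in Y}\frac{\eta(c)^2}{\sum_{T\supseteq c}\eta(T\setminus\{x\})}.$$
For fixed $x$, the sets $T\setminus\{x\}$ are distinct elements of $P_{m-1}$ containing $c\setminus\{x\}$. The sum of $\eta$ over all such elements is $(m-j+1)\eta(c\setminus\{x\})$. So the last denominator is at most $m\,\eta(c\setminus\{x\})$, which proves the case $i=1$.

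In general, each $f$ in the sum is joined to $c$ by $i!$ saturated chains in $P$. Along each of them the successive ratios of $\eta$ multiply to $\eta(c)/\eta(f)$. Applying the case $i=1$ at each step down from $c$, we bound the sum over all chains by $(m\lambda)^i$.
\end{proof}

\section{Main result}

We begin with the example which shows that the bound $d+s$ fails for $s=1$.

\begin{Example}\label{Q}
This is \cite[Remark 3.6]{DGKM} with the vertices renamed. Let $X$ be the simplicial complex with facets
$$abcb',\quad aa'bc,\quad aa'bb',\quad aa'b'c',\quad a'bb'c',$$
and let $A$ be its subcomplex with facets $a'bc$, $bcb'$, $bb'c'$, $ab'c'$. Both lists are shellings, so $K[X]$ and $K[A]$ have depths $4$ and $3$. Hence the kernel $M=I_A/I_X$ of $K[X]\to K[A]$ has depth $4$.

The poset $Q=X\setminus A$ of $M$ has $20$ elements. They are the five facets, the five edges $ab$, $ac$, $aa'$, $a'b'$, $a'c'$, the four triangles of
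$$C=\{abc,\ aa'b,\ aa'b',\ a'b'c'\},$$
and the six triangles $acb'$, $abb'$, $a'bb'$, $a'bc'$, $aa'c$, $aa'c'$. Among these six, two lie in a common facet only if they are consecutive among the first four. They then meet in $ab'$, $bb'$ or $a'b$, and these edges belong to $A$. Therefore
\begin{equation}\label{cover}
\text{every interval of $Q$ from an edge to a facet meets $C$.}
\end{equation}
There are five edges and $|C|=4$, so $\sdepth M\leq3$, while $d=2$.
\end{Example}

We shall see that such an obstruction cannot occur when the depth is large enough. Write $P_{<s}=P_0\cup\cdots\cup P_{s-1}$.

\begin{Lemma}\label{greedy}
Suppose that each $f\in P_{<s}$ is contained in a chosen $V_f\in P_s$, and that $[f,V_f]\cap[g,V_g]=\emptyset$ whenever $f,g$ are incomparable. Then $\sdepth_SI/J\geq d+s$.
\end{Lemma}

\begin{proof}
Go through $P_{<s}$ by increasing degree, and keep $[g,V_g]$ unless $g$ lies in an interval already kept. If $[g,V_g]$ meets an earlier interval $[f,V_f]$, then $f\subseteq g\subseteq V_f$. So the kept intervals are disjoint, and they cover $P_{<s}$. Complete the partition with singletons.
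\end{proof}

For $s=2$ we use a hypergraph version of Hall's theorem. The fractional width $w^*(\mathcal H)$ of a hypergraph is the minimum of $\sum_E\phi(E)$ over all $\phi:\mathcal H\to[0,\infty)$ such that $\sum_E\phi(E)|E\cap E'|\geq1$ for all $E'\in\mathcal H$. Suppose that, in a finite family of hypergraphs, the union of any $r\geq1$ members has $w^*>r-1$. Then by \cite[Theorem 1.5]{ABM} one can choose an edge from each member so that the chosen edges are pairwise disjoint.

\begin{Proposition}\label{two}
If $\depth_SI/J\geq d+12$, then $\sdepth_SI/J\geq d+2$.
\end{Proposition}

\begin{proof}
Apply Lemma \ref{weights} with $k=12$, $m=2$ and $\lambda=0.185>2/11$. For $f\in P_{<2}$ let $\mathcal H_f$ have the edges $[f,T]\setminus\{f\}$, where $f\subset T\in P_2$. Give such an edge $E$ the weight $w(E)=\eta(T)/\eta(f)$. The $\mathcal H_f$ have no common edges, and each has total weight $1$.

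The edges through a point of $P_1$ have total weight at most $2\lambda$. Those through a point of $P_2$ have total weight at most $\lambda+2\lambda^2$. An edge $E$ has one point in $P_2$ and at most two in $P_1$, so
$$\sum_{E'}w(E')|E\cap E'|\leq5\lambda+2\lambda^2<1.$$
Let $\mathcal H$ be a union of $r$ of the $\mathcal H_f$, and let $\phi$ be as in the definition of $w^*(\mathcal H)$. Then
$$r=\sum_{E'\in\mathcal H}w(E')\leq\sum_{E,E'\in\mathcal H}\phi(E)w(E')|E\cap E'|\leq\sum_{E\in\mathcal H}\phi(E).$$
So we can choose pairwise disjoint edges $[f,V_f]\setminus\{f\}$. For $f\neq g$, a common element of $[f,V_f]$ and $[g,V_g]$ must be $f$ or $g$, and then $f,g$ are comparable. Now Lemma \ref{greedy} applies.
\end{proof}

For general $s$ we use the Lov\'asz Local Lemma in the following form. Consider finitely many events, each determined by at most $t$ members of a finite family of independent random variables. Suppose that, for every variable, the probabilities of the events involving it have sum at most $1/(4t)$. Then with positive probability none of the events occurs. This is \cite[Lemma 5.1.1]{AS} with $x_E=2\Pr(E)$.

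\begin{Proposition}\label{random}
Let $s\geq2$, $\ell>0$ and $\delta=e^\ell\sum_{p\geq1}(2s\ell)^p/(p!)^2$. Suppose that
\begin{equation}\label{lll}
(s+2)\,\frac{\delta^s}{s!}\Big(\frac{\delta}{s+1}+4^s(e^\ell-1)\Big)\leq\frac14.
\end{equation}
If $\depth_SI/J\geq d+2s+4s^2/\ell$, then $\sdepth_SI/J\geq d+s$.
\end{Proposition}

\begin{proof}
Apply Lemma \ref{weights} with $k=\depth_SI/J-d$, $m=2s$ and $\lambda=\ell/m$. This is allowed because $k-m\geq m^2/\ell$. Independently for each $f\in P_{<s}$, choose a random $T_f\in P_m$ containing $f$, with $\Pr(T_f=T)=\eta(T)/\eta(f)$. If $f\cup g$ is contained in an element of $P_m$, then
$$\Pr(g\subseteq T_f)=\eta(f\cup g)/\eta(f).$$
For $f,g\in P_{<s}$ write $f\prec g$ if $|f|\leq|g|$ and $f\not\subseteq g$. We say that $f$ \emph{blocks} $g$ if $f\prec g$, $f\subseteq T_g$ and $g\subseteq T_f$. We need two estimates.

Fix $g$ and $T\in P_m$ containing $g$. Group the sets $f\prec g$ with $f\subseteq T$ according to $c=f\cup g$. There are at most $(2s)^p/p!$ sets $c$ with $|c\setminus g|=p$. We have $p\geq1$, and $|c\setminus f|\geq p$ because $|f|\leq|g|$. So Lemma \ref{weights}(2) gives
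\begin{equation}\label{down}
\sum_{f\prec g,\ f\subseteq T}\Pr(g\subseteq T_f)\leq\sum_{p\geq1}\frac{(2s)^p}{p!}\sum_{i\geq p}\frac{\ell^i}{i!}\leq\delta.
\end{equation}
Next fix $f$ and $T\in P_m$ containing $f$. If $f\prec g$ and $g\subseteq T$, there are at most $4^s$ possibilities for $c=f\cup g$, and $g\neq c$. The same lemma gives
\begin{equation}\label{up}
\sum_{g\succ f,\ g\subseteq T}\Pr(f\subseteq T_g)\leq4^s(e^\ell-1).
\end{equation}

For $g\in P_{<s}$ and a set $\mathcal F$ of $s+1$ elements $f\prec g$, let $E(g,\mathcal F)$ be the event that all members of $\mathcal F$ block $g$. It involves $s+2$ variables. Given $T_g$, the events ``$f$ blocks $g$'' are independent, and by \eqref{down} their probabilities have sum at most $\delta$. So for each $h\in P_{<s}$ we get
$$\sum_{\mathcal F}\Pr E(h,\mathcal F)\leq\frac{\delta^{s+1}}{(s+1)!}$$
and
$$\sum_g\sum_{\mathcal F\ni h}\Pr E(g,\mathcal F)\leq\frac{\delta^s}{s!}\sum_g\Pr(h\text{ blocks }g)\leq\frac{\delta^s}{s!}\,4^s(e^\ell-1).$$
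The last inequality follows from \eqref{up} by conditioning on $T_h$. By \eqref{lll} and the Local Lemma, the sets $T_f$ can be chosen so that every $g$ is blocked by at most $s$ elements.

For each $f$ which blocks $g$, delete from $T_g$ one element of $f\setminus g$. The remaining set contains $g$ and has at least $d+s$ elements. So it contains some $V_g\in P_s$ with $g\subseteq V_g$. Suppose that $f,g$ are incomparable, $|f|\leq|g|$, and $[f,V_f]$ meets $[g,V_g]$. Then $f\subseteq V_g\subseteq T_g$ and $g\subseteq V_f\subseteq T_f$. So $f$ blocks $g$, and an element of $f$ is missing from $V_g$, a contradiction. We conclude by Lemma \ref{greedy}.
\end{proof}

\begin{Theorem}\label{main}
If $\sdepth_SI/J=d+s$, then $\depth_SI/J\leq d+110s^3$, over every field $K$. If $s=1$, then $\depth_SI/J\leq d+11$. If $s$ exceeds an absolute constant, then $\depth_SI/J\leq d+130s^3/(\log s)^2$.
\end{Theorem}

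\begin{proof}
The cases $s=0$ and $s=1$ are Remark \ref{hall} and Proposition \ref{two}.

In Proposition \ref{random} take $\ell=1/(8s)$. Then $\delta<0.3$ and $e^\ell-1<0.07$, so the left side of \eqref{lll} is at most
$$\frac{s+2}{s!}\big(0.1\cdot0.3^s+0.07\cdot1.2^s\big).$$
This is less than $0.22$ for $s=2$, and it decreases with $s$. Hence, for $s\geq2$, depth at least $d+32s^3+2s$ implies Stanley depth at least $d+s$. Applying this to $s+1$, we see that $\sdepth_SI/J=d+s$ with $s\geq2$ forces
$$\depth_SI/J-d<32(s+1)^3+2(s+1)<110s^3.$$

For the last statement take $\ell=(\log s)^2/(32s)$. Since $\sum_p x^p/(p!)^2\leq e^{2\sqrt x}$, we have $\delta\leq e^\ell\sqrt s$. For large $s$ the left side of \eqref{lll} is thus at most $2(s+2)(8\sqrt s)^s/s!$, which tends to zero. So for large $s$, depth at least $d+2s+128s^3/(\log s)^2$ implies Stanley depth at least $d+s$. Again apply this to $s+1$.
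\end{proof}

\section{Around Theorem \ref{main}}

We now show that the bound in Theorem \ref{main} cannot be replaced by $d+s$ plus a constant. We keep the notation of Example \ref{Q}. For a family $\Sigma$ of sets, we regard the product $\Sigma^p$ as a family of subsets of $p$ disjoint copies of the vertex set. For a simplicial complex this is the $p$-fold join.

Tensor powers were suggested in \cite{K2} as a possible way to enlarge the gap, with the warning that Stanley depth is only superadditive. Property \eqref{cover} gives the upper bound that is needed.

\begin{Lemma}\label{power}
Every partition of $Q^p$ into intervals contains an interval $[f,T]$ with $|T|\leq19p/5$, and also an interval $[f',T']$ with $|f'|\geq11p/5$.
\end{Lemma}

\begin{proof}
The $5^p$ minimal elements of $Q^p$ have size $2p$ and are the bottoms of distinct intervals. Let $\prod_i[f_i,T_i]$ be one of these intervals, and call $i$ \emph{long} if $|T_i\setminus f_i|=2$. For each long $i$, by \eqref{cover}, the interval contains an element whose $i$-th coordinate is in $C$ and whose other coordinates are edges. Altogether $Q^p$ has $4p\cdot5^{p-1}$ elements with one coordinate in $C$ and edges elsewhere. So one of the $5^p$ intervals has at most $4p/5$ long coordinates. Its top has size at most $2p+p+4p/5$.

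For the second statement, argue in the same way with the $5^p$ maximal elements, using facets in place of edges. We find an interval with top of size $4p$ and bottom of size at least $4p-9p/5$.
\end{proof}

To pass from $Q$ to an ordinary complex we glue copies of $X$. The gluing of \cite[Theorem 3.1]{DGKM} requires an induced subcomplex, and $A$ is not induced. However, $A$ is the union of three induced subcomplexes, and we use one index for each of them.

Let $q\geq2$. For $(i,j,l)\in[q]^3$ let $X_{ijl}$, $A_{ijl}$, $Q_{ijl}$ be the copies of $X$, $A$, $Q$ on the vertices
$$a_{ij},\quad a'_{il},\quad b_l,\quad c_l,\quad b'_j,\quad c'_j.$$
Set $\Delta=\bigcup X_{ijl}$ and $\mathcal A=\bigcup A_{ijl}$. The complex $\Delta$ has $2q^2+4q$ vertices.

Each edge of $Q_{ijl}$ displays all three indices, so a face in $Q_{ijl}$ belongs to no other copy of $X$. Thus $\Delta$ is the disjoint union of $\mathcal A$ and the $q^3$ sets $Q_{ijl}$, and each $Q_{ijl}$ is closed upwards in $\Delta$. Of the $20$ faces of $A$, the empty face displays no index. The faces $b$, $c$, $bc$, $b'$, $c'$, $b'c'$ display one, and the other $13$ display two. Hence
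$$|\mathcal A|=13q^2+6q+1.$$

\begin{Lemma}\label{pigeon}
Let $\mathcal B\supseteq\mathcal A$ be a simplicial complex disjoint from all $Q_{ijl}$, and let $\Sigma=\Delta\cup\mathcal B$. Suppose that
\begin{equation}\label{few}
(20q^3+|\mathcal B|)^p-(20q^3)^p<q^{3p}.
\end{equation}
Then the conclusion of Lemma \ref{power} holds for every partition of $\Sigma^p$ into intervals.
\end{Lemma}

\begin{proof}
Call a product of $p$ sets of the form $Q_{ijl}$ a \emph{block}. There are $q^{3p}$ blocks. They are pairwise disjoint and closed upwards in $\Sigma^p$. So an interval meets at most one block, and it is contained in that block if its bottom is.

The left side of \eqref{few} counts the faces outside all blocks. Hence fewer than $q^{3p}$ intervals of the partition have their bottom outside all blocks, and some block meets none of these intervals. That block is a union of intervals of the partition, so Lemma \ref{power} applies to it.
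\end{proof}

If $p$ is fixed and $|\mathcal B|=O(q^2)$, then \eqref{few} holds for all large $q$.

\begin{Theorem}\label{ring}
For every $p\geq1$ there is a square free monomial ideal $J$ in a polynomial algebra $S$ over $K$ such that $S/J$ is Cohen--Macaulay of dimension $4p$ and $\sdepth_SS/J\leq19p/5$.
\end{Theorem}

\begin{proof}
Take a set $Z$ of four new vertices. Let $\mathcal B$ be the $3$-skeleton of the join of $\mathcal A$ with the simplex on $Z$. The Stanley--Reisner ring of this join is a polynomial ring in four variables over $K[\mathcal A]$, so it has depth at least $4$. Hence $K[\mathcal B]$ is Cohen--Macaulay of dimension $4$ by \cite[Exercise 5.1.23]{BH}.

For $\Sigma=\Delta\cup\mathcal B$ there is an exact sequence
$$0\to\bigoplus_{i,j,l}M_{ijl}\to K[\Sigma]\to K[\mathcal B]\to0,$$
where $M_{ijl}$ is spanned by the monomials with support in $Q_{ijl}$. Each $M_{ijl}$ is a copy of the module $M$ of Example \ref{Q} on which the other variables act as zero, so it has depth $4$. By the Depth Lemma, $K[\Sigma]$ is Cohen--Macaulay of dimension $4$.

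Therefore $S/J=K[\Sigma^p]=K[\Sigma]^{\otimes p}$ is Cohen--Macaulay of dimension $4p$, and its poset is $\Sigma^p$. Since $|\mathcal B|\leq16|\mathcal A|$, Lemma \ref{pigeon} applies for large $q$.
\end{proof}

\begin{Remark}
For $p=6$ the depth is $24$ and the Stanley depth is at most $22$. So the inequality $\sdepth_SS/J\geq\depth_SS/J-1$ is false.
\end{Remark}

\section{Stanley depth of ideals}

For a simplicial complex $\Sigma$ with vertices in a set $V$, let $L(\Sigma)\subseteq K[x_v:v\in V]$ be the ideal generated by the monomials $\prod_{v\notin F}x_v$, $F\in\Sigma$. Taking complements is an order reversing bijection from $\Sigma$ onto the poset of square free monomials of $L(\Sigma)$. Let $\Delta$ be the complex of Section 3.

\begin{Lemma}\label{pd}
$\pd L(\Delta)\leq2$.
\end{Lemma}

\begin{proof}
For subcomplexes of $\Delta$ write $\pi(\Sigma)=\pd L(\Sigma)$, always on the vertex set of $\Delta$. A simplex, including $\{\emptyset\}$, has $\pi=0$. The exact sequence
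$$0\to L(\Sigma\cap\Sigma')\to L(\Sigma)\oplus L(\Sigma')\to L(\Sigma\cup\Sigma')\to0$$
gives
$$\pi(\Sigma\cup\Sigma')\leq\max\{\pi(\Sigma),\ \pi(\Sigma'),\ \pi(\Sigma\cap\Sigma')+1\}.$$
In particular, a union of two simplices has $\pi\leq1$. By induction we also obtain the following rule. If several complexes have $\pi\leq t$, and any two of them meet in one fixed complex with $\pi\leq t-1$, then their union has $\pi\leq t$.

In the order of Example \ref{Q}, the second to fifth facets of $X$ meet the union of their predecessors in
$$abc,\qquad abb'\cup aa'b,\qquad aa'b',\qquad a'bb'\cup a'b'c'.$$
Each of these has $\pi\leq1$, so $\pi(X_{ijl})\leq2$. We now take the union over one index at a time.

For fixed $j,l$, any two of the $X_{ijl}$ meet in $b_lc_lb'_j\cup b_lb'_jc'_j$. So $X_{jl}=\bigcup_iX_{ijl}$ has $\pi\leq2$.

For fixed $l$, any two of the $X_{jl}$ meet in $\bigcup_ia'_{il}b_lc_l$. These triangles meet pairwise in $b_lc_l$, so their union has $\pi\leq1$. Hence $X_l=\bigcup_jX_{jl}$ has $\pi\leq2$.

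Finally, any two of the $X_l$ meet in $\bigcup_j\bigcup_ia_{ij}b'_jc'_j$. For each $j$ the inner union has $\pi\leq1$ as before, and the inner unions meet pairwise in $\{\emptyset\}$. So this intersection has $\pi\leq1$, and $\pi(\Delta)\leq2$.
\end{proof}

\begin{Theorem}\label{ideal}
For every $p\geq1$ there is an ideal $I$ in a polynomial algebra $S$ over $K$, generated by square free monomials of a single degree $d$, such that
$$\depth_SI=d+2p\qquad\text{and}\qquad\sdepth_SI\leq d+9p/5.$$
\end{Theorem}

\begin{proof}
Choose $q$ so that \eqref{few} holds for $\mathcal B=\mathcal A$, and let $I=L(\Delta^p)$. This ideal is generated in degree $d=n-4p$, where $n=p(2q^2+4q)$.

The complex $\Delta$ has $5q^3$ facets and $10q^3+4q^2<15q^3$ triangles. So Remark \ref{hall} gives $\pd L(\Delta)\geq2$, and equality holds by Lemma \ref{pd}. Since $I$ is the tensor product over $K$ of $p$ copies of $L(\Delta)$, we get $\depth_SI=n-2p=d+2p$.

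By taking complements, a partition of the poset of $I$ into intervals becomes a partition of $\Delta^p$. By Lemma \ref{pigeon}, the latter has an interval whose bottom has size at least $11p/5$. The top of the corresponding interval of monomials has degree at most $n-11p/5=d+9p/5$.
\end{proof}

\begin{Corollary}\label{explicit}
Stanley's Conjecture is false for monomial ideals, over every field. For $q=14$ the ideal $L(\Delta)$ has $13720$ generators of degree $444$ in $448$ variables. Its depth is $446$ and its Stanley depth is $445$.
\end{Corollary}

\begin{proof}
We have $|\mathcal A|=2633<2744=q^3$, so the above proof applies with $p=1$. The Stanley depth is not $444$, by Remark \ref{hall}.
\end{proof}

\begin{Remark}
This ideal has projective dimension $2$. That is the least possible, because Stanley's Conjecture holds for ideals of projective dimension at most $1$ by \cite[Corollary 7.2]{K1}. By the main theorem of \cite{K2}, Corollary \ref{explicit} also disproves the conjecture that the Betti poset determines the Stanley projective dimension.
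\end{Remark}

\begin{Corollary}\label{all}
For every $s\geq1$ there is a square free monomial ideal $I$, generated in a single degree $d$, with $\sdepth_SI=d+s$ and $\depth_SI\geq d+\lceil10s/9\rceil$.
\end{Corollary}

\begin{proof}
Let $r=\lfloor(s-1)/9\rfloor$ and $p=5r+1$. The ideal of Theorem \ref{ideal} has depth $d+10r+2$ and Stanley depth at most $d+9r+1\leq d+s$. The difference is at least $r+1=\lceil s/9\rceil$. Adjoining a variable to $S$ raises both invariants by one \cite[Lemma 3.6]{HVZ}, so we may adjoin variables until the Stanley depth is $d+s$.
\end{proof}

\begin{Remark}\label{open}
Let $\varphi(s)$ be the supremum of $\depth_SI/J-d$ over all square free factors with $\sdepth_SI/J=d+s$, where $d$ and $n$ vary. Popescu's theorem says that $\varphi(0)=0$. We have proved that $\varphi(s)$ is always finite, that $2\leq\varphi(1)\leq11$, and that
$$\lceil10s/9\rceil\leq\varphi(s)=O\big(s^3/(\log s)^2\big).$$
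We do not know the value of $\varphi(1)$, nor whether $\varphi$ grows linearly.
\end{Remark}

\end{document}
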